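\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\dz}{\,d_\eps z}
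\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\allowdisplaybreaks[2]

\title[The Vlasov-Maxwell Limit Beyond the Fermi Momentum]{The Vlasov-Maxwell Limit of Quantum Electrodynamics with Cutoffs Far Beyond the Fermi Momentum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Vlasov-Maxwell system for point charges from the Pauli-Fierz dynamics of $N$ fermions: Convergence of the particles and of the quantized field to a strong solution persists as long as this solution exists and its particles are slower than light. The Coulomb interaction is not regularized, and the ultraviolet cutoff may be any sequence $\Lambda\to\infty$ with $\Lambda=o(N^{2/3})$. The charges may thus be far smaller than their mean distance $N^{-1/3}$, in which case the vacuum fluctuations of the Lorentz force are far larger than the mean field. Our range of cutoffs is exactly the one in which uncorrelated states have the classical energy in the limit; the previous derivation kept the cutoff fixed and led to a regularized system. The proof rests on a relative energy whose linear part is cut off, following an idea of Fischer for reaction-diffusion equations, and on a dressing of the phase-space density by the hard photons.
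\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ spinless fermions of unit mass and charge $N^{-1/2}$ coupled to the quantized electromagnetic field, in units in which the speed of light is $1$ and Planck's constant is $\eps:=N^{-1/3}$. The Hilbert space $\mathcal H$ is the tensor product of the antisymmetric subspace of $L^2(\R^{3N})$ and the photon Fock space. Let $Q(k):=k\otimes k/|k|^2$ and $P:=1-Q$, and let $a(k)$ be the transverse annihilation operators, so that $[a_m(k),a_n^*(k')]=P_{mn}(k)\delta(k-k')$. With $D:=-i\nabla$, the field amplitude and the vector potential are
\begin{align*}
\alpha_\perp(x):=\frac{\eps^2}{(2\pi)^{3/2}}\int\sqrt{2|k|}\,a(k)e^{ik\cdot x}\,dk,
\qquad
A:=\Re\big(\kappa(D/\Lambda)|D|^{-1}\alpha_\perp\big).
\end{align*}
Here $\kappa$ is a bump function and $\Lambda$ is the ultraviolet cutoff; one may think of $1/\Lambda$ as the radius of the charges. Set $\bv_j:=-i\eps\nabla_j-A(x_j)$ and $V(x):=1/(4\pi|x|)$. The state evolves by $i\eps\partial_t\Psi=H\Psi$ with the \emph{Pauli-Fierz Hamiltonian} \cite{SpohnBook} $H:=N(K+U+\cF)$, where
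\begin{align*}
K:=\frac1{2N}\sum_j\bv_j^2,\qquad
U:=\frac1{N^2}\sum_{i<j}V(x_i-x_j),\qquad
\cF:=\frac12\int\alpha_\perp^*\cdot\alpha_\perp\,dx.
\end{align*}
For $N,\Lambda\to\infty$ one expects the \emph{Vlasov-Maxwell system}
\begin{align}
\label{VM}
\begin{aligned}
&\partial_tf+v\cdot\nabla_xf+(\bar E+v\times\bar B)\cdot\nabla_vf=0,
\\
&\partial_t\bar E=\curl\bar B-\bar\jmath,\quad
\partial_t\bar B=-\curl\bar E,\quad
\dv\bar E=\bar\rho,\quad \dv\bar B=0,
\end{aligned}
\end{align}
with $\bar\rho=\int f\,dv$ and $\bar\jmath=\int vf\,dv$.

The microscopic derivation of \eqref{VM} is a long-standing problem. For classical particles, Golse \cite{Golse} obtained a regularized relativistic system, and Lazarovici \cite{Lazarovici} removed the regularization for rigid charges whose radius shrinks like a small power of $N$. For fermions without radiation field, Vlasov equations were derived for regular potentials in \cite{NarnhoferSewell,SpohnVlasov,ChenLeeLiew}; see \cite{PRSS,ChongLaflecheSaffirio,ChenLeeLiew2} for conditional results, milder singularities, and regularized Coulomb forces, and \cite{ChenStegmueller} for external magnetic fields. The closest work is that of Leopold \cite{Leopold}, which builds on Leopold and Saffirio \cite{LeopoldSaffirio}. In the present scaling, it derives the Vlasov-Maxwell system for \emph{extended} charges from the Pauli-Fierz dynamics. Both the coupling to the field and the Coulomb potential are smeared by a fixed form factor, and the constants depend triple-exponentially on a norm of this form factor.

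In Theorem~\ref{Theorem} we obtain \eqref{VM} itself, for all diverging cutoffs $\Lambda=o(N^{2/3})$. Two difficulties have to be overcome.

The first is that only the energy and the Pauli principle provide bounds which are uniform in $\Lambda$. We therefore need a weak-strong stability estimate. Let us explain it formally for a bounded solution $(F,E,B)$ of \eqref{VM} with finite energy and current $j$. The usual relative energy is the energy minus its linearization at the strong solution. As the kinetic energy is linear in $F$, only $\frac12\int|E-\bar E|^2+|B-\bar B|^2$ remains. Its derivative $-\int(j-\bar\jmath)\cdot(E-\bar E)$ need not even be defined, because fast particles may prevent $j$ from being square-integrable.

An analogous obstruction occurs for reaction-diffusion equations, where large concentrations may prevent the reaction rates from being integrable. Fischer \cite{Fischer} resolved it by keeping the entropy intact and \emph{cutting off only the linear part} of the relative entropy. Large values are then governed by the entropy inequality alone, and the functional becomes coercive where the cutoff acts. We apply this idea to the kinetic energy. Let $\fe(v):=1+|v|^2/2$, and let $\chi$ be a phase-space cutoff which equals $1$ on $\supp f$. With $J:=\int\chi vF\,dv$ one finds
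\begin{align*}
&\frac{d}{dt}\bigg(\int\fe F-\int\chi\fe F+\frac12\int|E-\bar E|^2+|B-\bar B|^2\bigg)
\\&
=\int(j-J)\cdot\bar E-\int\fe F\big(\partial_t+v\cdot\nabla_x+(E+v\times B)\cdot\nabla_v\big)\chi-\int(J-\bar\jmath)\cdot(E-\bar E).
\end{align*}
For a suitable $\chi$, the first two terms are bounded above by a multiple of the functional. The last one involves only particles which are slower than light. We remove it by subtracting from the field the part that travels with these particles. This part is one derivative smoother than its source, as observed by Glassey and Strauss \cite{GlasseyStrauss} and by Bouchut, Golse, and Pallard \cite{BGP}. It then suffices to control $\chi F-f$ in $H^{-1}$, in the spirit of \cite{Yudovich,Loeper}. The whole argument applies to operator-valued $F$, $E$, and $B$. We take for $F$ the occupation numbers of wave packets, an operator version of the Husimi measures in \cite{ChenLeeLiew} (compare also \cite{GolsePaul}).

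The second difficulty arises once $\Lambda$ reaches the Fermi wave number $1/\eps=N^{1/3}$. The vacuum fluctuations of the electric field are of size $(\eps\Lambda)^2$, and a single photon can then change the velocity of a particle by an amount of order one or more. Consequently $F$ does not satisfy the Vlasov equation up to an error which is small at fixed times. We show that the error is nevertheless small after integration in time. To this end, we dress each wave packet by its linear response to the hard photons, in the manner of a normal form \cite{Nelson,Shatah}. The absorption of a hard photon can be resonant, but only for a thin set of velocities, which is harmless as in velocity averaging \cite{DiPernaLionsVM}. To bound the nonlinear terms, we split the field locally into a part that resembles the vacuum and a part of finite energy; a related splitting is used in Euclidean field theory \cite{BarashkovGubinelli}. The vacuum part contributes errors of size $\eps^2\Lambda=\Lambda N^{-2/3}$.

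{\bf Notation.}
$B_r$ is the ball of radius $r$ around $0$, and $\la k\ra:=(1+|k|^2)^{1/2}$. Points of phase space are written $z=(q,v)$. For operators we set $\Re X:=(X+X^*)/2$, $\Im X:=(X-X^*)/2i$, and $X\circ Y:=(XY+YX)/2$. Given the state $\Psi$, we write $\la X\ra:=\la\Psi,X\Psi\ra$ and, for operator-valued functions, $(X,Y):=\int\la X\Psi,Y\Psi\ra$. Norms like $\|X\Psi\|_{H^{-1}}$ are those of $\mathcal H$-valued functions. The derivative $\partial_tX$ of an operator is its explicit time derivative plus $\frac i\eps[H,X]$. We write $\dG(O):=\sum_jO_j$, and $c^*(\psi)$, $c(\psi)$ are the fermionic creation and annihilation operators.

\section{Main Results}

We make the following assumptions on the cutoff.
\begin{itemize}
\item[(A1)] The function $\kappa\in C_c^\infty(B_1;[0,1])$ is radial and equals $1$ on $B_{1/2}$.
\item[(A2)] The sequence $\Lambda=\Lambda_N$ satisfies $\Lambda\to\infty$ and $\Lambda N^{-2/3}\to0$.
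\end{itemize}
For every $N$ and $\Lambda$, the operator $H$ is self-adjoint on the domain of $-\sum_j\Delta_j+\cF$ \cite{Hiroshima,HaslerHerbst}. We allow $\mathcal H$ to carry an additional tensor factor on which no operator acts. By purification, all statements thus cover mixed states.

\begin{definition}[Strong solutions]
\label{DefStrong}
A distributional solution $(f,\bar E,\bar B)$ of \eqref{VM} on $[0,T]$ is called a strong solution if $f$ is a bounded, weakly continuous family of probability densities supported in a fixed compact subset of $\R^3\times B_1$, if $(\bar E,\bar B)\in C([0,T];L^2)$, and if
\begin{align*}
\|\nabla(\bar E,\bar B)(t)\|_{L^p}\le Cp\qquad\text{for all }2\le p<\infty,\ 0\le t\le T.
\end{align*}
\end{definition}

The fields are then bounded, continuous, and log-Lipschitz in space. The density is transported by the characteristic flow \cite{DiPernaLionsODE}, and the energy
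\begin{align*}
\mathcal H_{cl}:=\frac12\int|v|^2f\,dz+\frac12\int|\bar E|^2+|\bar B|^2\,dx
\end{align*}
is conserved. If $f(0)\in C_c^\infty(\R^3\times B_1)$ and the initial fields belong to all $H^s$ and satisfy the constraints, a strong solution exists for some $T>0$ \cite{Wollman,Degond}. We set
\begin{align*}
\bar\alpha:=|D|^{-1}\curl\bar B-i\bar E,\qquad \bar A:=|D|^{-2}\curl\bar B.
\end{align*}
Note that $\bar\alpha$ is bounded in $H^1\cap W^{1,6}$ and that $\bar A$ has an integrable Fourier transform.

\begin{definition}[Convergence of states]
\label{DefConv}
Normalized states $\Psi_N$ are said to converge to a classical state $(f,\bar E,\bar B)$ if the following conditions hold as $N\to\infty$.
\begin{itemize}
\item[(C1)] For every $\sa\in C_c^\infty(\R^6)$, with Weyl quantization $\sa^W=\sa^W(x,-i\eps\nabla)$,
\begin{align*}
\Big\|\Big(\frac1N\dG(\sa^W)-\int\sa(x,v+\bar A(x))f(x,v)\,dx\,dv\Big)\Psi_N\Big\|\to0.
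\end{align*}
\item[(C2)] $\|(\alpha_\perp-P\bar\alpha)\Psi_N\|_{L^2(\R^3)}\to0$.
\item[(C3)] $\limsup_N\la\Psi_N,H\Psi_N\ra/N\le\mathcal H_{cl}$.
\end{itemize}
\end{definition}

Condition (C1) is a law of large numbers. It implies that for every $n$ the Wigner transform of the normalized $n$-particle density matrix converges in distributions to the $n$-fold tensor power of $f(x,p-\bar A(x))$. Condition (C2) states that the energy per particle of all photons outside of the classical field tends to zero.

The standard examples are products of Slater determinants and coherent states. We call a fermionic state \emph{uncorrelated} if its two-particle density matrix is bounded above by $(1-\mathrm{Ex})\,\omega\otimes\omega$. Here $\omega$ is the one-particle density matrix, $\tr\omega=N$, and $\mathrm{Ex}$ exchanges the two particles. Slater determinants satisfy this with equality.

\begin{proposition}
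\label{InitialData}
Assume (A1) and $\Lambda\to\infty$. Let $(f,\bar E,\bar B)$ be the initial value of a strong solution, subject to the Pauli bound $f\le(2\pi)^{-3}$. Then there exist uncorrelated states such that the Wigner transform of $\omega_N/N$ tends to $f(x,p-\bar A(x))$ and $N^{-1}\tr(-i\eps\nabla-\bar A)^2\omega_N\to\int|v|^2f$. For any such states, the product $\Psi_N$ with the coherent state of amplitude $1_{\{|D|>1/N\}}P\bar\alpha$ satisfies (C1), (C2), and
\begin{align*}
\la\Psi_N,H\Psi_N\ra/N=\mathcal H_{cl}+c_\kappa\Lambda^2N^{-4/3}+o(1)
\end{align*}
with a constant $c_\kappa>0$. In particular, (C3) holds if and only if $\Lambda=o(N^{2/3})$.
\end{proposition}

We now state our main result.

\begin{theorem}[Derivation of the Vlasov-Maxwell system]
\label{Theorem}
Assume (A1) and (A2), and let $(f,\bar E,\bar B)$ be a strong solution of \eqref{VM} on $[0,T]$. If $\Psi_N$ converges to $(f,\bar E,\bar B)(0)$ in the sense of Definition~\ref{DefConv}, then $e^{-itH/\eps}\Psi_N$ converges to $(f,\bar E,\bar B)(t)$ for every $t\in[0,T]$.
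\end{theorem}

\begin{remark}
The initial states need not have product form or satisfy commutator bounds. On the other hand, the theorem gives no rate, and the particles converge in a weaker topology than in the result of \cite{Leopold} for a fixed cutoff. Condition (A2) is optimal in the sense of Proposition~\ref{InitialData}. We make no claim about larger cutoffs, for which a self-energy would have to be subtracted in (C3).
\end{remark}

\section{Proof of the Convergence to the Vlasov-Maxwell System}

Section~\ref{SecEnergy} collects consequences of the conservation of energy. In Section~\ref{SecCoercivity} we define the adjusted relative energy and prove that it is coercive. Section~\ref{SecEstimate} bounds its growth in terms of the residual in the Vlasov equation. This residual is estimated in Sections~\ref{SecSoft} and~\ref{SecHard}, and Section~\ref{SecProof} concludes the proof.

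Throughout, $\Psi=\Psi(t)$ is a normalized solution with $\la H\ra\le C_0N$. Constants $C$ depend only on $C_0$, the strong solution, and fixed cutoff profiles. We use two lengths $\eps\le\lambda\le\ell\le1$ and set
\begin{align*}
\mu:=\eps/\lambda,\qquad\theta:=\eps/\ell,\qquad L:=1+\eps\Lambda,\qquad r:=\mu+\ell^{1/2}+\eps^2\Lambda+\Lambda^{-1}.
\end{align*}
By (A2) we have $\eps L\to0$, and we assume $\eps L\le1$. Modes with $|k|\le1/\lambda$ are called \emph{soft} and modes with $1/\lambda<|k|\le\Lambda$ \emph{hard}; all other modes are decoupled. Accordingly we write $A=A_s+A_h$, and $\cF_s$ for the energy of the soft modes.

Whenever we differentiate in time, we assume in addition that
\begin{align}
\label{SecondMoment}
\|H\Psi\|\le E_*N.
\end{align}
For fixed $N$, the operators whose expectations we differentiate are $H$-bounded, as are their adjoints. Their commutators with $H$ are computed on smooth compactly supported vectors with finitely many photons. These form a core, and the resulting identities extend by continuity to quadratic forms on the domain of $H$.

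\subsection{Consequences of the energy bound}
\label{SecEnergy}

The Pauli principle enters through the inequalities
\begin{align}
\label{Pauli}
\|\dG(O)\|\le\|O\|_{\tr},\qquad\|c(\psi)\|\le\|\psi\|_{L^2}.
\end{align}
The operators $A(x)$ commute with each other. In the Gaussian representation of Fock space \cite{Janson} they act by multiplication with a smooth random field, so \eqref{Pauli} may be applied for each value of this field.

For $X=m(D)(\alpha_\perp-h)$ with a function $h$, the commutation relations give
\begin{align}
\label{Vacuum}
\|X(x)^*\Phi\|^2\le\|X(x)\Phi\|^2+C\eps^4\int|m(k)|^2|k|\,dk\;\|\Phi\|^2.
\end{align}
Together with Plancherel's theorem and $\|\alpha_\perp\Phi\|_{L^2}^2=2\la\Phi,\cF\Phi\ra$, this bounds all linear fields in $L^2$ of a bounded set.

\begin{lemma}
\label{Moments}
Under \eqref{SecondMoment} we have $\la\cF^2\ra+2\la U\cF\ra\le E_*^2+C$.
\end{lemma}
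\begin{proof}
Expanding the square gives $E_*^2\ge\la\cF^2\ra+2\la U\cF\ra+2\Re\la K\cF\ra$. Moreover,
\begin{align*}
2\Re\la K\cF\ra=\sum_{m=1}^3\Big(\la\bv_{1,m}\cF\bv_{1,m}\ra+\frac12\la[\bv_{1,m},[\bv_{1,m},\cF]]\ra\Big).
\end{align*}
We have $[\bv_1,\cF]=-i\eps^4\Im(\kappa(D/\Lambda)\alpha_\perp)(x_1)$, and this field is divergence-free. The sum of the double commutators is therefore a constant of size $C\eps^8\Lambda^3\le C$.
\end{proof}

We shall need products of hard fields which do not commute. As in the theory of joint measurements \cite{ArthursKelly}, we add a second copy $a'$ of the hard modes and let $\tilde\Psi$ be the product of $\Psi$ with its vacuum. For a hard linear field $X$, let $\tilde X=X+X'$ be obtained by replacing $a(k)$ by $a(k)+a'(k)^*$. All $\tilde X$ and their adjoints commute. Between vectors of the form $\tilde\Phi$, $\tilde\Psi$ we have $X=\tilde X$ and
\begin{align}
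\label{Wick}
X_1X_2=\tilde X_1\tilde X_2-\la X_1'X_2'\ra,\qquad
X_1X_2X_3=\tilde X_1\tilde X_2\tilde X_3-\sum_{i<j}\la X_i'X_j'\ra\tilde X_l,
\end{align}
where $l$ is the remaining index. We call the subtracted terms \emph{contractions}.

We represent the soft modes and the two copies of the hard modes on a Gaussian space, with vacuum measure $\mathbb P$, on which $A_s$ and $\tilde\alpha_h$ act by multiplication. For the hard modes this is the representation defined by the conjugation $(h,h')\mapsto(\overline{h'},\overline h)$. The energy $\tilde\cF$ of all these modes has the quadratic form $\int|w^{1/2}\nabla\Phi|^2\,d\mathbb P$, where $\nabla$ is the Malliavin gradient and $w=\eps^4|k|\le1$. Note that $\|\tilde\cF\tilde\Psi\|\le\|\cF\Psi\|$. The next lemma is a weighted version of the argument of Otto and Villani \cite{OttoVillani}.

\begin{lemma}
\label{Gaussian}
Let $\sd\ge0$ be a function of the fields $(|D|A_s,\tilde\alpha_h)$ which is $1$-Lipschitz with respect to shifts of these fields in $L^2(\R^3)$. Let $\sd_0:=\|\sd\|_{L^2(\mathbb P)}$. Then for normalized $\Phi$
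\begin{align*}
\|\sd\Phi\|\le\sd_0+C\|\tilde\cF^{1/2}\Phi\|,\qquad
\|\sd^2\Phi\|\le C\big(1+\sd_0^2+\|\tilde\cF\Phi\|\big).
\end{align*}
\end{lemma}
\begin{proof}
A Cameron-Martin vector $h$ shifts the fields by at most $C|w^{1/2}h|$ in $L^2$. Hence $|w^{-1/2}\nabla\sd|\le C$. By approximation we may assume that $\sd$ is bounded and, for the first bound, that $\Phi$ is smooth and cylindrical. Let $P_s$ be the Ornstein-Uhlenbeck semigroup and $m(s):=\int P_s(\sd^2)|\Phi|^2\,d\mathbb P$. From $\nabla P_s=e^{-s}P_s\nabla$ we get $|w^{-1/2}\nabla P_s(\sd^2)|\le Ce^{-s}(P_s\sd^2)^{1/2}$. Thus
\begin{align*}
|m'(s)|=\Big|\int\nabla P_s(\sd^2)\cdot\nabla|\Phi|^2\,d\mathbb P\Big|\le Ce^{-s}m(s)^{1/2}\|\tilde\cF^{1/2}\Phi\|.
\end{align*}
As $m(\infty)=\sd_0^2$, the first bound follows. For the second, apply the first to $\sd\Phi$ and use $\|\sd\Phi\|^2\le\|\sd^2\Phi\|$ and
\begin{align*}
\|\tilde\cF^{1/2}\sd\Phi\|^2=\Re\la\sd^2\Phi,\tilde\cF\Phi\ra+\int|w^{1/2}\nabla\sd|^2|\Phi|^2\,d\mathbb P\le\|\sd^2\Phi\|\|\tilde\cF\Phi\|+C.
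\end{align*}
\end{proof}

\subsection{Coercivity properties of the adjusted relative energy}
\label{SecCoercivity}

\subsubsection*{The cutoff}
Let $\cU:=(v,\bar E+v\times\bar B)$. There are $\bar R,\delta_0>0$ and a Lipschitz function $\chi(t,z)\in[0,1]$, supported in $\cZ:=B_{\bar R}\times B_{1-\delta_0}$ and equal to $1$ on $\supp f(t)$, such that
\begin{align}
\label{Chi}
\chi':=(\partial_t+\cU\cdot\nabla_z)\chi\ge0,\qquad|\nabla_{t,z}\chi|^2\le C(1-\chi).
\end{align}
Indeed, let $\varpi(s)=Cs\log(e+1/s)$ be a modulus of continuity of $\cU$ on $\R^3\times B_1$. The distance $d(t,z)$ to $\supp f(t)$ satisfies $(\partial_t+\cU\cdot\nabla)d\le\varpi(d)$ there. Let $\dot s=\varpi(2s)$; by Osgood's criterion, $s(T)$ is small if $s(0)>0$ is small. Set $\chi:=\vartheta(d/s)$, with $\vartheta$ smooth, nonincreasing, equal to $1$ on $(-\infty,1]$, and vanishing on $[2,\infty)$. Then \eqref{Chi} holds, since $|\vartheta'|^2\le C(1-\vartheta)$.

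\subsubsection*{The phase-space density}
Fix a real $\varphi_1\in C_c^\infty(B_1)$ with $\|\varphi_1\|_{L^2}=1$, and let $\varphi(y):=\mu^{3/2}\varphi_1(\mu y)$. For $\psi$ supported in $B_{1/\mu}$ define
\begin{align*}
\psi^z(x):=\eps^{-3/2}\psi(y)e^{i(v+A_s(q))\cdot y},\qquad x=q+\eps y,
\end{align*}
and $c_z(\psi):=c(\psi^z)$. Let $\Pi_z:=|\varphi^z\ra\la\varphi^z|$ and
\begin{align*}
F(z):=(2\pi)^{-3}\dG(\Pi_z),\qquad G:=\chi F-f,\qquad J:=\int\chi vF\,dv.
\end{align*}
With $d_\eps z:=(2\pi\eps)^{-3}dz$, Plancherel's theorem shows that $(2\pi\eps)^{-3}\int\Pi_z\,dv$ is multiplication by $\lambda^{-3}\varphi_1^2((x-q)/\lambda)$, so that $\int\Pi_z\dz=1$. Hence $\int F\,dz=1$, and $0\le F\le(2\pi)^{-3}$ by \eqref{Pauli}. When applied to a state, $\Pi_z$ acts on the first particle. We have
\begin{align}
\label{LocalVelocity}
\bv\psi^z=\big((v-i\nabla-\cA)\psi\big)^z,\qquad\cA(y):=A_h(q+\eps y)+\delta A(y),
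\end{align}
where $\delta A(y):=A_s(q+\eps y)-A_s(q)$.

To measure the soft field, set for $n\in\lambda\mathbb Z^3\cap B_{\bar R+1}$
\begin{align*}
\sg_n^2:=\lambda^{-3}\sum_{|\nu|\le12}\int_{|x-n|<3\lambda}|(\lambda\partial)^\nu\nabla A_s|^2\,dx.
\end{align*}
Let $\sg(q):=\sg_n$ for the lattice point $n$ nearest to $q$, and define $\sg'$ in the same way without the term $\nu=0$. By Sobolev's inequality, $|(\lambda\partial)^\nu\nabla A_s(x)|\le C\sg(q)$ for $|x-q|\le\lambda$ and $|\nu|\le10$; for $\nu\neq0$ the same holds with $\sg'$. By \eqref{Vacuum}, $\|\sg\Psi\|_{L^2(B_{\bar R})}\le C$.

\subsubsection*{The fields}
Let $\zeta\in C_c^\infty(B_1)$ be a radial probability density, with Fourier transform normalized by $\hat\zeta(0)=1$. Let $\zeta_\ell:=\ell^{-3}\zeta(\cdot/\ell)$ and $V_\ell:=\zeta_\ell*\zeta_\ell*V$. By Newton's theorem, $0\le V-V_\ell\le V1_{B_{2\ell}}$. We set
\begin{align*}
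\alpha:=\alpha_\perp+\frac iN\sum_j\nabla(\zeta_\ell*V)(\cdot-x_j),\qquad
U':=\frac1{N^2}\sum_{i<j}(V-V_\ell)(x_i-x_j)\ge0,
\end{align*}
and introduce the multipliers $\Omega:=|k|P$,
\begin{align*}
S:=\kappa(k/\Lambda)P+\hat\zeta(\ell k)Q,\qquad
\Sigma:=\kappa(\ell k)\kappa(k/\Lambda)P+\hat\zeta(\ell k)Q.
\end{align*}
With the current $j(x):=N^{-1}\sum_i\delta(x-x_i)\circ\bv_i$, the commutation relations and the continuity equation yield
\begin{align}
\label{Maxwell}
&\partial_t\alpha=-i\Omega\alpha+iSj,\qquad\partial_t\bar\alpha=-i\Omega\bar\alpha+i\bar\jmath,
\\
\label{EnergySplit}
&\frac HN=K+U'+\frac12\int\alpha^*\cdot\alpha\,dx-\frac{V_\ell(0)}{2N}.
\end{align}
We define $E:=-\Im\Sigma\alpha$, $B:=\curl|D|^{-1}\Re\Sigma\alpha$, and
\begin{align*}
\gamma:=\alpha-\Sigma\bar\alpha,\qquad\cK:=E-\bar E+v\times(B-\bar B).
\end{align*}
Since $E-\Sigma^2\bar E=-\Im\Sigma\gamma$, and similarly for $B$, \eqref{Vacuum} gives
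\begin{align}
\label{Force}
\|\cK\Psi\|_{L^2(\cZ)}^2\le C\big(\|\gamma\Psi\|_{L^2}^2+\theta^4+\ell^2+\Lambda^{-2}\big).
\end{align}
The field carried by the slow particles is
\begin{align*}
\beta:=\cT G:=\int g(D,v)G(\cdot,v)\,dv,\qquad
g:=\vartheta_0(v)\,\Sigma\Big(\frac{Pv}{1+|k|-k\cdot v}-\frac{k}{1+|k|^2}\Big),
\end{align*}
where $\vartheta_0\in C_c^\infty(B_1)$ equals $1$ on $B_{1-\delta_0}$. All $v$-derivatives of $g$ are $O(\la k\ra^{-1})$, and $g$ and $k\otimes g$ are Mikhlin multipliers uniformly in $v$, $\ell$, and $\Lambda$. Thus $\cT$ is uniformly bounded from $H^{-1}(\R^6)$ to $L^2(\R^3)$, from $L^2$ to $H^1$, and from $L^6$ to $W^{1,6}$.

\subsubsection*{The functional}
The \emph{adjusted relative energy} is
\begin{align*}
\cE:=\la K\ra+1-\int\chi\fe\la F\ra\,dz+\la U'\ra+\frac12\|(\gamma-\beta)\Psi\|_{L^2}^2+\frac12\|G\Psi\|_{H^{-1}}^2.
\end{align*}
We compare it to the nonnegative quantity $\cD:=\tau+\la U'\ra+\|\gamma\Psi\|_{L^2}^2+\|G\Psi\|_{H^{-1}}^2$, where
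\begin{align*}
\tau:=\int(1-\chi)\Big(\|\Pi_z\Psi\|^2+\frac12\|\Pi_z\bv_1\Psi\|^2\Big)\dz.
\end{align*}

\begin{lemma}
\label{Coercivity}
We have $C^{-1}\cD-Cr\le\cE\le C\cD+Cr$. Moreover, $Z:=S(\Sigma\bar\alpha+\beta)$ satisfies
\begin{align}
\label{Current}
|(Z,j-J)|\le C(\tau+r).
\end{align}
\end{lemma}
\begin{proof}
By antisymmetry, \eqref{Pauli}, \eqref{LocalVelocity}, and \eqref{Vacuum},
\begin{align}
\label{CoreVelocity}
\int\chi\|\Pi_z(\bv_1-v)\Psi\|^2\dz\le C\int_\cZ\big\la\|(i\nabla+\cA)\varphi\|_{L^2}^2\big\ra\,dz\le C(\mu^2+\lambda^2+\eps^4\Lambda^2).
\end{align}
We have $\la F\ra\,dz=\|\Pi_z\Psi\|^2\dz$ and $\la K\ra=\frac12\int\|\Pi_z\bv_1\Psi\|^2\dz$. The first three terms of $\cE$ therefore add up to $\tau+O(r)$. As $\|\beta\Psi\|_{L^2}\le C\|G\Psi\|_{H^{-1}}$, the first claim follows.

By antisymmetry, $(Z,j-J)=(Z,j_1)$ with
\begin{align*}
j_1(x):=\delta(x-x_1)\circ\bv_1-(2\pi\eps)^{-3}\int\chi(x,v)v\,\Pi_{(x,v)}\,dv.
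\end{align*}
Write $Z=Z_1+Z'$, where $Z_1$ is the contribution of the first particle to the sum defining $F$. In Fourier variables, $\|\hat Z_1(k)\|\le CN^{-1}|\Sigma(k)|\la k\ra^{-1}$ and $\|\hat\jmath_1(k)\Psi\|\le C(1+\eps|k|)$. Hence $|(Z_1,j_1)|\le C/(N\ell^2)\le C\eps$.

On vectors which are antisymmetric in $x_2,\ldots,x_N$, the matrix elements of $Z'$ are bounded in $W^{1,6}$ by \eqref{Pauli}. Since $\Sigma$ smooths at scale $\ell$, we obtain
\begin{align*}
\|Z'(x)\|\le C,\qquad\|Z'(x)-Z'(x')\|\le C|x-x'|^{1/2},\qquad\|\nabla Z'(x)\|\le C\ell^{-1/2}.
\end{align*}
Up to an error $C\eps\ell^{-1/2}$, the first part of $j_1$ thus contributes
\begin{align*}
\la Z'(x_1)\Psi,\bv_1\Psi\ra=\int\la\Pi_zZ'(x_1)\Psi,\Pi_z\bv_1\Psi\ra\dz.
\end{align*}
By the formula for $\int\Pi_z\,dv$, replacing $Z'(x_1)$ by $Z'(q)$ costs $C\lambda^{1/2}$. As $Z'(q)$ commutes with $\Pi_z$, we conclude that
\begin{align*}
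(Z',j_1)=\int\big\la Z'(q)\Pi_z\Psi,(1-\chi)\Pi_z\bv_1\Psi+\chi\Pi_z(\bv_1-v)\Psi\big\ra\dz+O(r).
\end{align*}
Now \eqref{Current} follows from the definition of $\tau$ and from \eqref{CoreVelocity}.
\end{proof}

\subsection{Estimate for the adjusted relative energy}
\label{SecEstimate}

Define the residual
\begin{align*}
\cR:=\partial_tF+v\cdot\nabla_qF+\dv_v\big(F(E+v\times B)\big)
\end{align*}
and the test operator
\begin{align*}
b:=\chi b_0,\qquad b_0:=-\fe+G^\flat-\cT^*(\gamma-\beta),\qquad G^\flat:=(1-\Delta_z)^{-1}G.
\end{align*}

\begin{proposition}
\label{RelativeEnergy}
For almost every $t\in[0,T]$ we have, with $C$ independent of $E_*$,
\begin{align*}
\frac{d\cE}{dt}\le C(\cD+r)\log\Big(e^2+\frac1{\cD+r}\Big)+\Re(b,\cR).
\end{align*}
\end{proposition}
\begin{proof}
The equation for $G$ reads
\begin{align}
\label{EquationG}
\partial_tG+\dv_z(\cU G)=\cS+\chi\cR,\qquad\cS:=-\dv_v(\chi F\cK)+\nabla_v\chi\cdot F\cK+\chi'F.
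\end{align}
By \eqref{Force}, \eqref{Chi}, and $F^2\le F$, we have $\|\cS\Psi\|_{H^{-1}}^2\le C(\cD+r)$.

To treat the transport term, we cut off $\cU$ smoothly outside of $\cZ$. Let $u:=G^\flat\Psi$ and $y:=\|u\|_{H^1}^2=\|G\Psi\|_{H^{-1}}^2$. Since $G$ is bounded and supported in $\cZ$, the function $u$ is bounded in $H^2\cap W^{1,\infty}$. H\"older's inequality gives $\||\nabla\cU||\nabla u|\|_{L^2}\le Cpy^{1/2-1/p}$, and we choose $p=2\log(e^2+1/y)$. Writing $G\Psi=(1-\Delta)u$ and integrating by parts, we obtain
\begin{align}
\label{Transport}
\begin{aligned}
\|\cU G\Psi\|_{H^{-1}}&\le Cy^{1/2}\log(e^2+1/y),
\\
|\Re(G^\flat,\dv_z(\cU G))|&\le Cy\log(e^2+1/y).
\end{aligned}
\end{align}
Both right-hand sides are increasing in $y$.

For $|v|\le1-\delta_0$ we have
\begin{align*}
i(\Omega-k\cdot v)g=i\Sigma v-i\Sigma\Big(\frac{Pv}{1+|k|-k\cdot v}+\frac{Qv}{1+|k|^2}\Big).
\end{align*}
Like $g$ and $\nabla_vg$, the last term defines a bounded map from $H^{-1}$ to $L^2$. Applying $\cT$ to \eqref{EquationG} and using \eqref{Maxwell}, we therefore get
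\begin{align*}
\partial_t(\gamma-\beta)=-i\Omega(\gamma-\beta)+i(Sj-\Sigma J)-\cS'-\cT(\chi\cR),
\end{align*}
where $\|\cS'\Psi\|_{L^2}\le C(\|G\Psi\|_{H^{-1}}+\|\cU G\Psi\|_{H^{-1}}+\|\cS\Psi\|_{H^{-1}})$.

Conservation of energy and \eqref{EnergySplit} give $\frac d{dt}\la K+U'\ra=-\Re(\alpha,iSj)$. Since $\gamma-\beta=\alpha-(\Sigma\bar\alpha+\beta)$, the uncontrolled term $\Re(\alpha,iSj)$ cancels, and we arrive at
\begin{align*}
\frac{d\cE}{dt}={}&-\int\fe\chi'\la F\ra\,dz-\Re\int\fe\nabla_v\chi\cdot\la F\cK\ra\,dz-\Re\big[(J,E)+(\alpha,i\Sigma J)\big]
\\&
-\Re\big(\Sigma\bar\alpha+\beta,i(Sj-\Sigma J)\big)
+\Re\big[(G^\flat,\cS-\dv_z(\cU G))-(\gamma-\beta,\cS')\big]+\Re(b,\cR)
\\=:{}&I+II+III+IV+V+\Re(b,\cR).
\end{align*}
By \eqref{Chi} we have $I\le0$ and $|II|\le C\tau^{1/2}\|\cK\Psi\|_{L^2(\cZ)}\le C(\cD+r)$.

In $III$, the longitudinal parts cancel exactly. The transverse parts cancel up to the commutator of $\Sigma\alpha_\perp(q)$ with $J(q)$. The commutator of $\Sigma\alpha_\perp(q)$ with $A_s(q)$ is a constant of size $C\eps^4\ell^{-3}$, and the derivative of $F$ with respect to $A_s(q)$ is bounded by $C/\mu$. Hence $|III|\le C\lambda$.

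As $(\Sigma\bar\alpha+\beta)\Psi$ is bounded in $H^1$, replacing $\Sigma J$ by $SJ$ in $IV$ costs $C\ell$. Then \eqref{Current} gives $|IV|\le C(\tau+r)$. Finally, $V$ is controlled by \eqref{Transport} and the bounds for $\cS$ and $\cS'$.
\end{proof}

The remaining task is to show that the residual is small in the following sense.

\begin{proposition}
\label{Consistency}
For all $E_*,\eta>0$ there is $N_0$ with the following property. For every $N\ge N_0$ and every solution satisfying \eqref{SecondMoment} there exist $\eps\le\lambda\le\ell$ with $\mu+\ell\le\eta$ and
\begin{align*}
\sup_{t\le T}\Big|\int_0^t(b,\cR)\,dt'\Big|\le\eta.
\end{align*}
\end{proposition}

In its proof, we fix a parameter $\varrho\ge2$ and small numbers $\theta\le\mu\le\delta_0^2/4$ and then let $N\to\infty$. All constants may now depend on $E_*$. Constants $C_\varrho$ may also depend on $\varrho$, and constants $C_*$ on $\varrho$ and $\mu$, \emph{but not on $\theta$}. Terms $o(1)$ tend to zero for fixed $\varrho,\mu,\theta$, uniformly in $t$ and $\Psi$. Let $\cF_{gap}$ be the energy of the modes with $\theta/2\le\eps|k|\le2\varrho\mu$, and set
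\begin{align*}
\Theta(t):=\la\cF_{gap}\ra^{1/2}+\theta/\mu+\mu^{1/4}.
\end{align*}
We split $\cR=\cR_s+\cR_h$, where
\begin{align*}
\cR_h:=\frac i\eps[\dG(I_h),F],\qquad I_h:=\frac12\bv^2-\frac12(\bv^s)^2,\qquad\bv^s:=-i\eps\nabla-A_s.
\end{align*}

\subsection{The soft photons and the Coulomb interaction}
\label{SecSoft}

For an operator-valued function $R(z)$, let $\|R\|_*$ be the supremum of $\|mR\Psi\|_{L^2_vH^{-1}_q}$ over all functions $m$ with $|m|\le1_\cZ$. The functions $b_0\Psi$ and $\nabla_vb_0\Psi$ are bounded in $L^2_vH^1_q$ on bounded sets. Hence
\begin{align}
\label{Pairing}
|(b,\dv_qR_0+\dv_vR_1+R_2)|\le C\big(\|R_0\Psi\|_{L^2(\cZ)}+\|R_1\|_*+\|R_2\|_*\big).
\end{align}
Clearly $\|R\|_*\le\|R\Psi\|_{L^2(\cZ)}$. We may also regard vectors as functions of a variable $X$, which is either the field or the position of one particle. If $\|(R(z)\Psi)(X)\|\le w(z,X)h(X)$, the embedding $L^{6/5}\subset H^{-1}$, applied for each $X$, gives
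\begin{align}
\label{Sobolev}
\|R\|_*^2\le C\int_{B_1}\int\|w(\cdot,v,X)\|_{L^{6/5}(B_{\bar R})}^2h(X)^2\,dX\,dv.
\end{align}

\begin{lemma}
\label{Soft}
We have $\cR_s=\dv_qR_0+\dv_vR_1+R_2$, where the right-hand side of \eqref{Pairing} is at most $C\Theta+o(1)$.
\end{lemma}
\begin{proof}
For $\mathsf k\in C_c^\infty(B_1\times B_1)$, the operator with kernel
\begin{align}
\label{Kernel}
\lambda^{-3}\mathsf k\Big(\frac{x-q}\lambda,\frac{x'-q}\lambda\Big)e^{i(v+A_s(q))\cdot(x-x')/\eps}
\end{align}
has trace norm at most $C\|\mathsf k\|_{C^7}$, as one sees by expanding $\mathsf k$ in a Fourier series. Let $\Pi_z[h]$ be the operator with kernel $\Pi_z(x,x')\int_0^1h(sx+(1-s)x')\,ds$. Direct computation gives
\begin{align}
\label{Commutators}
\frac i\eps[h,\Pi_z]=\dv_v\Pi_z[\nabla h],\qquad
\frac i\eps[\bv^s_m,\Pi_z]=-\partial_{q_m}\Pi_z+\sum_n\partial_{v_n}\Pi_z[h_{mn}],
\end{align}
where $h_{mn}(x):=\partial_mA_{s,n}(q)-\partial_nA_{s,m}(x)$.

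\emph{Kinetic energy.} By \eqref{Commutators},
\begin{align*}
\frac i{2\eps}[(\bv^s)^2,\Pi_z]=-\dv_q(\bv^s\circ\Pi_z)+\sum_{m,n}\partial_{v_n}\big(\bv^s_m\circ\Pi_z[h_{mn}]\big).
\end{align*}
Replacing $\bv^s$ by $v$ and $h_{mn}$ by $h_{mn}(q)$ produces the terms $-v\cdot\nabla_q\Pi_z$ and $-\dv_v(\Pi_z\,v\times\curl A_s(q))$. By \eqref{LocalVelocity} and \eqref{Kernel}, the errors in the two fluxes have trace norms at most
\begin{align*}
C(\mu+\lambda\sg)\qquad\text{and}\qquad C(\sg'+\mu\sg+\lambda\sg^2).
\end{align*}
Splitting the modes at $\eps|k|=\theta/2$ and using \eqref{Vacuum}, we get $\|\sg'\Psi\|_{L^2(B_{\bar R})}\le C\Theta$. For $Y_s:=\lambda^3\sum_n\sg_n^2$, Lemmas~\ref{Moments} and~\ref{Gaussian} give $\|Y_s\Psi\|\le C$. Since $\|\lambda\sg^2\|_{L^{6/5}}\le C\lambda^{1/2}Y_s$, the quadratic term is $o(1)$ by \eqref{Sobolev}.

\emph{Field energy.} Let $E_s:=-\frac i\eps[N\cF,A_s]$. Then $[E_{s,m}(q),A_{s,n}(q)]=ic_1\delta_{mn}$ with $|c_1|\le C\eps^4\lambda^{-3}$. As $F$ depends on the field only through $v+A_s(q)$,
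\begin{align}
\label{Ito}
\frac i\eps[N\cF,F]=-\dv_v\Big(FE_s+\frac{ic_1}2\nabla_vF\Big).
\end{align}
The second flux is $O(\eps)$. The fields $E_s-PE$ and $\curl A_s-B$ only contain modes in the gap, so they contribute at most $C\Theta$.

\emph{Coulomb energy.} The commutator equals
\begin{align*}
\frac{1}{(2\pi)^3N}\sum_j\sum_{i\neq j}\frac i\eps[V(\cdot-x_j),\Pi_z]_i.
\end{align*}
For fixed $x_j$ we may apply \eqref{Pauli} to the inner sum. For the part $V-V_\ell$, the one-particle operator has trace norm at most $C(\eps\lambda)^{-1}1_{\{|q-x_j|\le3\ell\}}$. For the part $V_\ell$ we use \eqref{Commutators}; the flux differs from $\nabla V_\ell(q-x_j)\Pi_z$ by at most $C\lambda(\ell+|q-x_j|)^{-3}$ in trace norm. For fixed $\mu$ and $\theta$, both bounds are $O(\eps^{1/2})$ in $L^{6/5}(dq)$, so \eqref{Sobolev} applies for each $j$. Adding the terms $i=j$ to the main flux costs $C/(N\ell^2)$ in operator norm. What results is $-\dv_v(F\,QE)$.
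\end{proof}

\subsection{The hard photons}
\label{SecHard}

We first record two further properties of the test operator, which acts trivially on the hard modes. Let $M:=1+\cF_s+U$.

\begin{lemma}
\label{TestOperator}
For all vectors $\Phi$, all $v$, and all $\xi\in L^2(B_{1/\mu})$,
\begin{align}
\label{BoundB}
&\|b\Phi\|_{L^6_q}+\|b^*\Phi\|_{L^6_q}+\ell^{1/2}\|b\Phi\|_{L^\infty_q}\le C\|M^{1/2}\Phi\|,
\\
\label{CommutatorB}
&\big\|[b(z)^*,c_z^*(\xi)c_z(\varphi)]\big\|\le C\eps\|\xi\|_{L^2}.
\end{align}
\end{lemma}
\begin{proof}
The operator $G^\flat$ is bounded. The term $\cT^*(\gamma-\beta)$ only involves the soft and longitudinal parts of $(\gamma-\beta)\Phi$, whose $L^2$ norm is at most $C\|M^{1/2}\Phi\|$. Thus \eqref{BoundB} follows from $|g|\le C\la k\ra^{-1}$ and $\int|g|^2\,dk\le C/\ell$, with \eqref{Vacuum} for the adjoint.

Next, $b(z)$ is the sum of a scalar, a soft linear field, and an operator $N^{-1}\dG(O)$. We claim that $\|O\|\le C\eps^{-2}$. The contributions of $\cT^*\beta$ and $\cT^*Q\alpha$ to $O$ are bounded by $C/\ell$. For $G^\flat$, the kernel of $(1-\Delta_z)^{-1}$ is at most $C|z-z'|^{-4}$. We use $\|\Pi_{z'}\|=1$ where $|z-z'|\le\eps^{1/2}$, and $\int\Pi_{z'}\,d_\eps z'=1$ elsewhere. This proves the claim, and \eqref{Pauli} gives \eqref{CommutatorB} for this part of $b$. The commutator of the soft field with $A_s(q)$ is $O(\eps^4\ell^{-2})$, so this field contributes at most $C\eps^4\ell^{-2}\mu^{-1}\|\xi\|_{L^2}$.
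\end{proof}

\begin{lemma}
\label{Hard}
We have
\begin{align*}
\sup_{t\le T}\Big|\int_0^t(b,\cR_h)\,dt'\Big|\le C\varrho^{-2}+C_\varrho\int_0^T\Theta\,dt+C_*\theta^{1/2}+o(1).
\end{align*}
\end{lemma}
\begin{proof}
In this proof, wave vectors are measured in units of $1/\eps$. We write
\begin{align*}
A_h(x)=\sum_\pm\int_{\mu<|k|\le L}A^\pm(k)e^{ik\cdot x/\eps}\,dk,
\end{align*}
where $A^+$ annihilates and $A^-$ creates photons, so that $i[N\cF,A^\pm(k)]=\mp i|k|A^\pm(k)$. If $X$ arises from $A_h$ by inserting symbols bounded by $m(k)$, then \eqref{Vacuum} gives
\begin{align}
\label{Linear}
\|\tilde X\tilde\Psi\|_{L^2(B_{\bar R+1})}^2\le C\eps^2\int\frac{m(k)^2}{|k|^2}\,d\mathfrak m(k)+C\eps^2\int_{|k|\le L}\frac{m(k)^2}{|k|}\,dk.
\end{align}
Here $\mathfrak m$ is the distribution of the field energy over the wave vectors $\pm k$, a measure of mass at most $C$.

We abbreviate $\{\psi,\psi'\}:=(2\pi)^{-3}\,2\Re\big(c_z^*(\psi)c_z(\psi')\big)$, also for functions whose values are polynomials in the hard fields. By \eqref{LocalVelocity},
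\begin{align}
\label{HardResidual}
\eps\cR_h=\big\{i\big(-A_h\cdot(v-i\nabla)+A_h\cdot\delta A+\tfrac12|A_h|^2\big)\varphi,\varphi\big\}.
\end{align}
Note that $\{ic\varphi,\varphi\}=0$ for real constants $c$.

\emph{Step 1: The dressing.} Let $\omega_\pm:=\mp|k|+v\cdot k+|k|^2/2$ and
\begin{align*}
\vartheta_\pm&:=\Big(1-\kappa\Big(\frac{k}{2\varrho\mu}\Big)\Big)\Big(1-\kappa\Big(\frac{\omega_\pm}{\mu^{1/2}|k|}\Big)\Big),
\qquad
\psi_k^\pm:=\frac{\vartheta_\pm}{\omega_\pm}\Big(1+\frac{ik\cdot\nabla}{\omega_\pm}\Big)(v-i\nabla)\varphi,
\end{align*}
where $\kappa$ also denotes its even profile. We define
\begin{align*}
\psi(y):=\sum_\pm\int A^\pm(k)\cdot\psi_k^\pm(y)\,e^{ik\cdot(q/\eps+y)}\,dk,\qquad F^\sharp:=\{\psi,\varphi\}.
\end{align*}
For $|v|\le1-\delta_0$ we have
\begin{align}
\label{Denominators}
|\omega_\pm|\ge\delta_0|k|/2\quad\text{if }|k|\le\delta_0,\qquad|\omega_\pm|\ge|k|^2/4\quad\text{if }|k|\ge8.
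\end{align}
On the support of $\vartheta_\pm$ we also have $|k|\ge\varrho\mu$ and $|\omega_\pm|\ge\mu^{1/2}|k|/2$. Thus
\begin{align*}
\psi(y)=\sum_{|\nu|\le2}u_\nu(q+\eps y)\,\partial^\nu\varphi(y),
\end{align*}
where $u=(u_\nu)$ are hard fields depending on $v$. Their symbols are smooth and of order $-2$, with constants $C_*$. By \eqref{Pauli} and \eqref{Linear},
\begin{align}
\label{SizeDressing}
\|F^\sharp\Psi\|_{L^2(\cZ)}\le C_*\eps.
\end{align}

We now compute $\eps(\partial_t+v\cdot\nabla_q)F^\sharp$, keeping the hard fields in $F^\sharp$ to the right of the fermionic operators. On a function $\psi^z$, the kinetic energy acts as $\frac i2(v-i\nabla-\cA)^2$. Apart from the dependence of $\psi$ on $q$, the derivative $\eps v\cdot\nabla_q$ acts as
\begin{align*}
-v\cdot\nabla-iv\cdot(v+A_s(q))+i\eps y\cdot(v\cdot\nabla)A_s(q).
\end{align*}
Imaginary constants cancel between $c_z^*$ and $c_z$. What remains of the sum is $-\frac i2\Delta+iI'$, where
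\begin{align*}
I':=-\cA\cdot(v-i\nabla)+\tfrac12|\cA|^2+\eps y\cdot(v\cdot\nabla)A_s(q).
\end{align*}
The operator $-\frac i2\Delta$, the free motion of the hard field, and the dependence of $\psi$ on $q$ together act on $\psi_k^\pm$ as $i(\omega_\pm-ik\cdot\nabla-\frac12\Delta)$. Adding \eqref{HardResidual}, we obtain
\begin{align}
\label{Dressed}
\cR_h+(\partial_t+v\cdot\nabla_q)F^\sharp=\eps^{-1}(\mathcal L+\mathcal N)+R_{ph}+R_{Coul}+R_{cur}.
\end{align}
The linear part is $\mathcal L:=\{i\psi',\varphi\}+\{\psi,-\frac i2\Delta\varphi\}$, where $\psi'$ is defined like $\psi$ with $\psi_k^\pm$ replaced by
\begin{align}
\label{LinearError}
(\vartheta_\pm-1)(v-i\nabla)\varphi+\vartheta_\pm\frac{(k\cdot\nabla)^2}{\omega_\pm^2}(v-i\nabla)\varphi-\frac12\Delta\psi_k^\pm.
\end{align}
The nonlinear part is
\begin{align*}
\mathcal N:=\big\{i(A_h\cdot\delta A+\tfrac12|A_h|^2)\varphi+iI'\psi,\varphi\big\}+\{\psi,iI'\varphi\},
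\end{align*}
up to the order of the hard fields, which only affects the contractions in \eqref{Wick}. The terms $R_{ph}$ and $R_{Coul}$ are the commutators $\frac i\eps[N\cF_s,F^\sharp]$ and $\frac i\eps[NU,F^\sharp]$. The term $R_{cur}$ comes from the source $iSj$ in the equation for $u$.

\emph{Step 2: The linear part.} The factor $1-\vartheta_\pm$ is the sum of $\kappa(k/2\varrho\mu)$ and a resonant part. The first summand defines a self-adjoint divergence-free field $A_g$ with modes in the gap. By \eqref{Commutators}, the term $\eps^{-1}\{-iv\cdot A_g\varphi,\varphi\}$ is a divergence in $v$. By \eqref{Kernel} and \eqref{Vacuum}, its flux is at most $C_\varrho\Theta$ in $L^2(\cZ)$, just as for $\sg'$. The term $\eps^{-1}\{A_g\cdot\nabla\varphi,\varphi\}$ is at most $C_\varrho\Theta$ by \eqref{Linear}, because $\|\nabla\varphi\|_{L^2}\le C\mu\le C|k|$.

By \eqref{Denominators}, the resonant part is supported in $\delta_0\le|k|\le8$. For each $k$, it vanishes unless $v$ lies in a slab of width $2\mu^{1/2}$. Integrating \eqref{Linear} in $v$, we see that it contributes at most $C\mu^{1/4}$ to $\eps^{-1}\|\mathcal L\Psi\|_{L^2(\cZ)}$.

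For the last two terms of \eqref{LinearError} and for $\{\psi,-\frac i2\Delta\varphi\}$ we use \eqref{Linear} with
\begin{align*}
m=C\vartheta_\pm\Big(\frac{\mu^2}{|\omega_\pm|}+\frac{\mu^2|k|^2}{\omega_\pm^2}+\frac{\mu^3|k|}{\omega_\pm^2}\Big).
\end{align*}
This is at most $C\mu^2/|k|$ for $\varrho\mu\le|k|\le\delta_0$, at most $C\mu$ for $\delta_0\le|k|\le8$, and at most $C\mu^2/|k|^2$ for $|k|\ge8$. These terms therefore contribute $C(\varrho^{-2}+\mu)$. In total,
\begin{align}
\label{EstimateL}
\eps^{-1}|(b,\mathcal L)|\le C\varrho^{-2}+C_\varrho\Theta.
\end{align}

\emph{Step 3: Splitting off the vacuum.} Fix $v$ and a lattice point $n$. On the ball $|x-n|<3\lambda$, we take norms and derivatives in the variable $x/\eps$. Let $\sigma_0\le C(\eps L)^2$ be the mean of $|\tilde A_h|^2$ under $\mathbb P$. We say that a pair of smooth functions $(A_0,u_0)$ with $\dv A_0=0$ has \emph{size} $s\ge1$ if
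\begin{align}
\label{Size}
\begin{aligned}
&\|A_0\|_{L^6}+\|\nabla u_0\|_{L^3}\le\eps Ls,\qquad\|u_0\|_{L^6}\le\eps s,
\\
&|A_0|^2-\sigma_0=W_0+\dv W_1\quad\text{with}\quad\|W_0\|_{L^3}+\|W_1\|_{L^3}\le\eps^2Ls^2.
\end{aligned}
\end{align}
Taking the infimum over all such $s$, $A_0$, $u_0$, we set
\begin{align*}
\sh_n:=\inf\Big(s^3+\eps^{-1}\big(\|\tilde A_h-A_0\|_{L^6}+\|\tilde u-u_0\|_{L^6}+\|\nabla(\tilde u-u_0)\|_{L^3}\big)\Big),
\end{align*}
and $Y_h:=\lambda^3\sum_n\sh_n^2$.

We verify the hypotheses of Lemma~\ref{Gaussian} for $Y_h^{1/2}$. A shift of $\tilde\alpha_h$ by $h$ changes $\tilde A_h$, $\tilde u$, and $\nabla\tilde u$ by functions whose squared $H^1(\R^3)$ norms in the variable $x/\eps$ are at most $C_*\eps^{-1}\|h\|_{L^2}^2$. By Sobolev's inequality on each ball, $Y_h^{1/2}$ is $C_*$-Lipschitz.

To bound its mean under $\mathbb P$, choose $(A_0,u_0)=(\tilde A_h,\tilde u)$, $W_0=(1-\Delta)^{-1}(|\tilde A_h|^2-\sigma_0)$, and $W_1=-\nabla W_0$. At each point, the Gaussian fields $\tilde A_h$ and $\nabla\tilde u$ have variance at most $C_*\eps^2L^2$, and $\tilde u$ has variance at most $C_*\eps^2$. By Wick's formula, $W_0$ and $W_1$ are centered with variance at most
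\begin{align*}
C\eps^4\int_{B_L}\int_{B_L}\frac{dk\,dk'}{|k||k'|\la k+k'\ra^2}\le C\eps^4\int_{B_L}\frac{1+\log(L/|k|)}{|k|}\,dk\le C\eps^4L^2.
\end{align*}
All moments of Gaussian polynomials of bounded degree are comparable \cite{Janson}. Hence $s^6$, and with it $Y_h$, has mean at most $C_*$.

Define $\sh(z)\ge1$ by the nearest lattice point, and let $\sfp:=\sh+\sg$ and $Y:=Y_h+Y_s$. Then $\int_{B_{\bar R}}\sfp^2\,dq\le CY$ and $\sfp^2\le C\lambda^{-3}Y$. We apply Lemma~\ref{Gaussian} to $\tilde\Psi$ and to $M^{1/2}\tilde\Psi$. By Lemma~\ref{Moments}, this gives $\|Y\tilde\Psi\|+\|Y_h^{1/2}M^{1/2}\tilde\Psi\|\le C_*$ uniformly in $v$. Consequently, in $L^2(\cZ)$,
\begin{align}
\label{BoundP}
\|\sfp\tilde\Psi\|\le C_*,\qquad\|(\eps\sfp+\eps^2\sfp^2)\tilde\Psi\|\le C_*\eps^{1/2}.
\end{align}
Using \eqref{BoundB} for each value of the hard field and H\"older's inequality in $q$, we also get
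\begin{align}
\label{Weighted}
\|\sh^{2/3}b\tilde\Psi\|+\|\sh^{2/3}b^*\tilde\Psi\|\le C_*,\qquad\|\sh b\tilde\Psi\|\le C_*\ell^{-1/2}.
\end{align}

\emph{Step 4: The nonlinear part.} By \eqref{Wick}, we may pass to $\tilde\Psi$ and fix the value of the hard field. For given $z$, choose $s,A_0,u_0$ which attain $\sh$ up to a factor $2$; in particular $s^2\le2\sh^{2/3}$. Let $\psi_0:=\sum_\nu u_{0,\nu}\partial^\nu\varphi$. We single out the term $\{\xi,\varphi\}$ with
\begin{align*}
\xi:=\tfrac i2(|A_0|^2-\sigma_0)\varphi-A_0\cdot\nabla\psi_0.
\end{align*}
With constants $C_*$, we have $\tilde\cA=A_0+O(\eps\sfp)$ and $\tilde\psi=O(\eps\sh)$ in $L^6$, as well as $\nabla\tilde\psi=\nabla\psi_0+O(\eps\sh)$ in $L^3$. The last term of $I'$ is $O(\eps\sg)$. H\"older's inequality gives the following bounds in $L^2(B_{1/\mu})$:
\begin{align*}
\|\tilde A_h\cdot\delta A\|+\big\||\tilde A_h|^2-|A_0|^2\big\|+\|\tilde\cA\tilde\psi\|+\|\tilde\cA\cdot\nabla\tilde\psi-A_0\cdot\nabla\psi_0\|&\le C_*\eps^2(Ls+\sh)\sfp,
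\\
\big\||\tilde\cA|^2\tilde\psi\big\|&\le C_*\eps^3(L^2s^2+\sfp^2)\sh.
\end{align*}
The product $\|\tilde\psi\|\|\tilde I'\varphi\|$ is bounded by the sum of the two right-hand sides.

Each contraction is a superposition of plane waves $e^{ik\cdot(y-y')}$, which do not change any $L^2$ norm. For a contraction of $A_h$ with $u$ or $\nabla u$, the total weight is at most $C_*\eps^2\int_{B_L}|k|^{-2}\,dk\le C_*\eps^2L$. For $A_h$ with itself it is at most $C(\eps L)^2$; in the term $\{i|A_h|^2\varphi,\varphi\}$ this contraction is a real constant and drops out. The contractions thus contribute at most
\begin{align*}
C_*\eps^2L\big(1+\eps(Ls+\sfp)\big)+C_*(\eps L)^2\eps\sh.
\end{align*}
By \eqref{Pauli} and $\eps L\le1$, the terms of $\eps^{-1}\mathcal N$ other than $\eps^{-1}\{\xi,\varphi\}$ therefore have norm at most
\begin{align*}
C_*\eps L\,\sh^{2/3}\sfp+C_*\sh(\eps\sfp+\eps^2\sfp^2)
\end{align*}
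for each value of the fields. By \eqref{BoundP} and \eqref{Weighted}, their pairing with $b$ is at most $C_*\eps L+C_*(\eps/\ell)^{1/2}$.

For $\xi$ we only have $\|\xi\|_{L^2}\le C_*(\eps L)^2s^2$, which need not be $o(\eps)$. Here we use the kinetic energy. By \eqref{Size},
\begin{align*}
\xi=\xi_0+\dv\xi_1,\qquad\xi_0:=\tfrac i2(W_0\varphi-W_1\cdot\nabla\varphi),\qquad\xi_1:=\tfrac i2W_1\varphi-A_0\psi_0,
\end{align*}
with $\|\xi_0\|_{L^3}+\|\xi_1\|_{L^3}\le C_*\eps^2Ls^2$. By \eqref{LocalVelocity}, we may write $\nabla=i(\tilde\bv-v+\tilde\cA)$ and let $\tilde\bv$ act on the state. Still for a fixed hard field, this yields
\begin{align*}
\|c_z(\xi)\tilde\Psi\|\le C_*\eps^2L\,\sh^{2/3}\Big(N^{1/2}\|1_{\{|x_1-q|\le\lambda\}}\tilde\bv_1\tilde\Psi\|+\|\sfp\tilde\Psi\|\Big).
\end{align*}
The square of the bracket has integral at most $C_*$ over $\cZ$ and the hard field. Indeed, $N\lambda^3=\mu^{-3}$, and in the full space $\|\tilde\bv_1\tilde\Psi\|^2\le2\la K\ra+C(\eps L)^2$.

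With $O:=c_z^*(\xi)c_z(\varphi)$, we have thus bounded $O^*\tilde\Psi$. For the other half of $\{\xi,\varphi\}$ we write
\begin{align*}
\la b\tilde\Psi,O\tilde\Psi\ra=\la O^*\tilde\Psi,b^*\tilde\Psi\ra+\la\tilde\Psi,[b^*,O]\tilde\Psi\ra.
\end{align*}
By \eqref{CommutatorB}, the commutator has norm at most $C_*\eps(\eps L)^2\sh^{2/3}$. All these bounds are independent of the choice of $(A_0,u_0)$, so we may integrate them. With \eqref{Weighted} we conclude that
\begin{align}
\label{EstimateN}
\eps^{-1}|(b,\mathcal N)|\le C_*\eps L+C_*\theta^{1/2}.
\end{align}

\emph{Step 5: The remaining terms in \eqref{Dressed}.} The term $R_{ph}$ is given by the analogue of \eqref{Ito}, with the derivatives acting only on the phases. These derivatives of $F^\sharp$ are bounded by $C_*\eps\sh$. Hence
\begin{align*}
|(b,R_{ph})|\le C_*\eps\|\sh b\tilde\Psi\|_{L^2(\cZ)}\big(1+\|E_s\Psi\|_{L^2(\cZ)}\big)=o(1).
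\end{align*}

For $R_{Coul}$, let $w(x):=\max(2\lambda,|x-q|)^{-2}$. We have
\begin{align*}
\eps^{-1}\big\|\big[V(\cdot-x_j),|\tilde\psi^z\ra\la\varphi^z|\big]\big\|_{\tr}\le C_*\|\tilde\psi\|_{H^1}w(x_j)\le C_*(\eps L\,\sh^{2/3}+\eps\sh)\,w(x_j).
\end{align*}
For $|x_j-q|>2\lambda$ this follows by subtracting $V(q-x_j)$, and otherwise from Hardy's inequality. Let $\sn:=N^{-1}\sum_jw(x_j)$. By \eqref{Pauli} and the Cauchy-Schwarz inequality in $j$, the operator $\sn^{-1/2}\tilde R_{Coul}\,\sn^{-1/2}$ is bounded by $C_*(\eps L\sh^{2/3}+\eps\sh)$. Moreover, $\tilde R_{Coul}$ commutes with $\sn$, since it moves particles only within a ball on which $w$ is constant. Finally,
\begin{align*}
\int\sn^2\,dq\le\frac{C}{N^2}\sum_{i,j}\frac1{\lambda+|x_i-x_j|}\le C(U+1).
\end{align*}
By \eqref{Weighted}, we get $(b,R_{Coul})=o(1)$.

The term $R_{cur}$ is obtained from $F^\sharp$ by replacing each $u_\nu(x)$ and $u_\nu(x)^*$ by an operator of the form
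\begin{align*}
\frac1{N\eps^2}\sum_j\mathsf k\Big(\frac{x-x_j}\eps\Big)\cdot\bv_j.
\end{align*}
The kernel $\mathsf k$ is divergence-free. Its Fourier transform is a smooth symbol of order $-3$ supported in $\varrho\mu\le|k|\le L$, so that $|\mathsf k(y)|\le C_*\log(2L)\la y\ra^{-4}$. For each $j$ we apply \eqref{Sobolev} with $X=x_j$ and
\begin{align*}
w=C_*\eps^{-2}\log(2L)\la(q-x_j)/\eps\ra^{-4}.
\end{align*}
If the fermionic operators act on the particles other than $j$, then by \eqref{Pauli} we may take $h(x_j)=\|(\bv_j\Psi)(x_j)\|$. If they act on particle $j$, we take the average of this function over the ball of radius $2\lambda$ around $x_j$. This gives $\|R_{cur}\|_*\le C_*\eps^{1/2}\log(2L)=o(1)$.

\emph{Step 6: Integration by parts.} We have
\begin{align*}
\int_0^t\big(b,(\partial_t+v\cdot\nabla_q)F^\sharp\big)\,dt'=(b,F^\sharp)\Big|_0^t-\int_0^t\big((\partial_t+v\cdot\nabla_q)b,F^\sharp\big)\,dt'.
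\end{align*}
The function $b\Psi$ is bounded in $H^1$. In view of \eqref{SizeDressing}, the right-hand side is $o(1)$ once we know that
\begin{align}
\label{DerivativeB}
\|(\partial_tb)\Psi\|_{L^2}\le C_*(L+\ell^{-1/2})+o(1).
\end{align}
By \eqref{HardResidual} and Step~3, the operator $\tilde\cR_h$ is bounded by $C_*(L\sfp+\eps\sfp^2)$ for each value of the fields. Hence \eqref{Sobolev} gives $\|\cR_h\|_*\le C_*L$. The self-adjoint operators $(1-\Delta_z)^{-1}$ and $\cT^*\cT$ map $L^2$ to functions with the regularity used in \eqref{Pairing}. By duality, \eqref{EquationG}, and Lemma~\ref{Soft}, the time derivatives of $G^\flat$ and $\cT^*\beta$ therefore contribute at most $C_*L+o(1)$. By \eqref{Maxwell} and $\|\hat\jmath(k)\Psi\|\le C(1+\eps|k|)$ in the original units, the derivative of $\cT^*\gamma$ contributes at most $C\ell^{-1/2}$. This proves \eqref{DerivativeB}.

The lemma now follows from \eqref{Dressed}, \eqref{EstimateL}, \eqref{EstimateN}, and Step~5.
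\end{proof}

\begin{proof}[Proof of Proposition~\ref{Consistency}]
By Lemmas~\ref{Soft} and~\ref{Hard}, the quantity in question is at most
\begin{align*}
C\varrho^{-2}+C_\varrho\Big(\int_0^T\la\cF_{gap}\ra\,dt\Big)^{1/2}+\Big(C_\varrho(\mu^{1/4}+\theta/\mu)+C_*\theta^{1/2}\Big)+o(1).
\end{align*}
Choose $\varrho$ such that the first term is at most $\eta/4$, and then an integer $n$ with $C_\varrho(C_0T/n)^{1/2}\le\eta/4$. Next, choose $\eta/2>\mu_1>\theta_1>\ldots>\mu_n>\theta_n$ successively so small that the third term is at most $\eta/4$ for each pair $(\mu_i,\theta_i)$ and that the intervals $[\theta_i/2,2\varrho\mu_i]$ are disjoint. As $\la\cF\ra\le C_0$, every solution satisfies $\int_0^T\la\cF_{gap}\ra\,dt\le C_0T/n$ for at least one of these pairs. For large $N$, the last term and $\ell$ are at most $\eta/4$ for all $n$ pairs.
\end{proof}

\subsection{Proof of the main result}
\label{SecProof}

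\begin{proof}[Proof of Theorem~\ref{Theorem}]
We first relate $\cD$ to Definition~\ref{DefConv}. Fix a time, and consider states $\Psi=\Psi_N$ with $\la H\ra\le C_0N$ and parameters with $\mu,\ell\to0$. Introduce the conditions
\begin{itemize}
\item[(W1)] $\big\|\int\sa(F-f)\,dz\,\Psi\big\|\to0$ for all $\sa\in C_c(\R^6)$,
\item[(W2)] $\Re(\Sigma\bar\alpha,\alpha_\perp)\to\|P\bar\alpha\|_{L^2}^2$.
\end{itemize}
Among states with $\la H\ra\le C_0N$, both conditions are stable under perturbations that tend to zero in norm. Indeed, (W1) involves bounded operators, and (W2) is the expectation of a symmetric operator $X$ with $X^2\le C(1+\cF)$.

\emph{Claim 1: (C2) implies (W2), and under (C2) the conditions (C1) and (W1) are equivalent.} The first assertion is clear. By (C2), Sobolev's inequality, and \eqref{Vacuum}, we have $(A_s-\bar A)\Psi\to0$ in $L^2_{loc}$. Let $F^0$ be defined like $F$ without $A_s$, so that $F(q,v)=F^0(q,v+A_s(q))$. As $F^0$ is bounded, for Lipschitz $\sa$ with compact support
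\begin{align*}
\Big\|\Big(\int\sa F\,dz-\int\sa(q,p-\bar A(q))F^0(q,p)\,dq\,dp\Big)\Psi\Big\|\to0.
\end{align*}
Both operators have norm at most $\sup|\sa|$, so this extends to $C_c(\R^6)$. For smooth $\sa$, the Weyl symbol of the one-particle operator in $\int\sa F^0$ is the convolution of $\sa$ with a Schwartz kernel of integral one, at scales $\lambda$ in $q$ and $\mu$ in $p$. By the Calder\'on-Vaillancourt theorem, $\int\sa F^0-N^{-1}\dG(\sa^W)\to0$ in norm. The claim follows.

\emph{Claim 2: (W1), (W2), and (C3) imply $\cD\to0$.} The function $G\Psi$ is bounded and supported in $\cZ$, and by (W1) its Fourier transform tends to zero pointwise. Hence $\|G\Psi\|_{H^{-1}}\to0$ and $\|\beta\Psi\|_{L^2}\to0$. By \eqref{EnergySplit},
\begin{align*}
\cE=\la H\ra/N+1-\int\chi\fe\la F\ra\,dz-\Re(\Sigma\bar\alpha,\alpha)+\frac12\|\bar\alpha\|_{L^2}^2+o(1).
\end{align*}
The probability densities $\la F\ra$ converge narrowly to $f$. Therefore the longitudinal part of $(\Sigma\bar\alpha,\alpha)$, which equals $\la(V_\ell*\bar\rho)(x_1)\ra$, tends to $\|Q\bar\alpha\|_{L^2}^2$. Using (W2) and (C3), we get
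\begin{align*}
\limsup\cE\le\mathcal H_{cl}-\frac12\int|v|^2f\,dz-\frac12\|\bar\alpha\|_{L^2}^2=0.
\end{align*}
Since $r\to0$, Lemma~\ref{Coercivity} proves the claim.

\emph{Claim 3: $\cD\to0$ implies (C2) and (W1).} For (C2), note that $\alpha_\perp-P\bar\alpha=P\gamma+(\Sigma-1)P\bar\alpha$. For (W1) it suffices to take $\sa$ smooth with $0\le\sa\le1$. Write $F-f=G+(1-\chi)F$. The operator $X=\int\sa(1-\chi)F\,dz$ satisfies $0\le X\le1$, so that $\|X\Psi\|^2\le\la X\ra\le\tau$.

We now prove the theorem. By (C3), we may take $C_0=\mathcal H_{cl}+1$. By Proposition~\ref{Consistency}, we can let $E_*=E_*(N)\to\infty$ so slowly that its conclusion holds with $\eta=1/E_*$. Let $\Psi_N'$ be the normalization of $1_{\{H\le E_*N\}}\Psi_N$. This state satisfies \eqref{SecondMoment}, and its mean energy does not exceed that of $\Psi_N$. Moreover, $\|\Psi_N'(t)-\Psi_N(t)\|$ is independent of $t$ and tends to zero. Let $\lambda$ and $\ell$ be given by Proposition~\ref{Consistency} for $\Psi_N'$. Then $r\to0$ by (A2).

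By Claim~1, the states $\Psi_N$, and hence also $\Psi_N'$, satisfy (W1) and (W2) at time $0$. By Claim~2, we have $\cD(0)\to0$ for $\Psi_N'$. Lemma~\ref{Coercivity} and Propositions~\ref{RelativeEnergy} and~\ref{Consistency} then give
\begin{align*}
\cD(t)+r\le o(1)+C\int_0^t(\cD+r)\log\Big(e^2+\frac1{\cD+r}\Big)\,dt'
\end{align*}
for $\Psi_N'$, uniformly in $t\le T$ and with $C$ independent of $E_*$. Osgood's lemma yields $\sup_{t\le T}\cD(t)\to0$.

By Claims~3 and~1, the states $\Psi_N'(t)$, and hence also $\Psi_N(t)$, satisfy (W1) and (W2). Condition (C3) holds for $\Psi_N(t)$ by conservation of energy. Claims~2, 3, and~1 now show that $\Psi_N(t)$ satisfies (C2) and (C1).
\end{proof}

\section{Uncorrelated States are Admissible}

\begin{proof}[Proof of Proposition~\ref{InitialData}]
Let $\Pi^0_{q,p}$ be defined like $\Pi_z$ without $A_s$ and with $\lambda=\eps^{1/2}$. Set
\begin{align*}
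\omega_N:=\eps^{-3}\int f(q,p-\bar A(q))\,\Pi^0_{q,p}\,dq\,dp.
\end{align*}
Then $0\le\omega_N\le1$ and $\tr\omega_N=N$. The two required limits hold because the wave packets have width $O(\eps^{1/2})$ in position and in momentum. By a theorem of Lieb \cite{Lieb}, every operator with $0\le\omega\le1$ and $\tr\omega=N$ is the one-particle density matrix of an $N$-fermion state whose two-particle density matrix is at most $(1-\mathrm{Ex})\,\omega\otimes\omega$. This proves existence.

Now take any sequence as in the statement. For a bounded $O\ge0$, the variance of $\dG(O)$ in an uncorrelated state is at most $\tr(\omega_NO^2)\le N\|O\|^2$. Adding a constant to $\sa^W$ for real $\sa$, we deduce (C1). Condition (C2) and $\la\cF\ra\to\frac12\|P\bar\alpha\|_{L^2}^2$ hold because the coherent state is an eigenvector of $\alpha_\perp$.

By (C1), the one- and two-particle position densities converge narrowly to $\bar\rho$ and $\bar\rho\otimes\bar\rho$. The one-particle density $\rho_N$ is bounded in $L^{5/3}$ by the Lieb-Thirring inequality $\int\rho_N^{5/3}\le CN^{-1}\tr(-\eps^2\Delta\,\omega_N)$ \cite{LiebThirring}. The part of $\la U\ra$ coming from distances below $s$ is at most
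\begin{align*}
\iint(V1_{B_s})(x-x')\rho_N(x)\rho_N(x')\,dx\,dx'\le C\|V1_{B_s}\|_{L^{5/2}},
\end{align*}
which tends to zero with $s$. Hence $\la U\ra\to\frac12\|Q\bar\alpha\|_{L^2}^2$.

In the coherent state, the mean of $A(x)$ converges uniformly to $\bar A(x)$, and its variance is $(2\pi)^{-3}\eps^4\int\kappa(k/\Lambda)^2|k|^{-1}\,dk$. It follows that
\begin{align*}
\la K\ra=\frac12\int|v|^2f\,dz+c_\kappa\eps^4\Lambda^2+o(1),\qquad c_\kappa:=\frac1{2(2\pi)^3}\int\frac{\kappa(k)^2}{|k|}\,dk.
\end{align*}
Adding the three contributions gives the asserted expansion of the energy.
\end{proof}

\end{document}
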